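\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb H}
\newcommand{\UU}{\mathbb U}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dd}{\mathbf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}

\title[SLE(8/3) in multiply connected domains]{Restricting SLE(8/3) to a domain with any number of holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the probability that chordal $\SLE_{8/3}$ stays in a given subdomain with $n$ holes and passes each hole on a prescribed side. The number, shape and position of the holes are arbitrary. The answer is a $3n$-fold contour integral of an explicit product over the Fuchsian group which uniformizes the subdomain. It extends the restriction formula of Lawler, Schramm, and Werner to all finitely connected domains.
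\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the probability that chordal $\SLE_{8/3}$ avoids several obstacles. We give an exact formula which holds for any finite number of obstacles of any shape.

Let $\gamma$ be a chordal $\SLE_{8/3}$ in the unit disk $\UU$ from $a$ to $b$, with law $P_{\UU,a\to b}$. It is a simple curve \cite{RS}, and the conjectured scaling limit of the self-avoiding walk. Let $D\subset\UU$ be a domain which agrees with $\UU$ near $a$ and $b$. Suppose first that $D$ is simply connected, and let $\varphi$ map the upper half-plane $\HH$ conformally onto $D$, with $\varphi(x)=a$ and $\varphi(y)=b$. Lawler, Schramm, and Werner \cite{LSW} proved that
\begin{equation}\label{E:LSW}
P_{\UU,a\to b}\{\gamma\subset D\}=\left|\frac{(a-b)^2}{\varphi'(x)\varphi'(y)}\right|^{5/8}|x-y|^{-5/4},
\end{equation}
and that, given this event, $\gamma$ is an $\SLE_{8/3}$ in $D$.

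Bauer \cite{Bauer} asked for the expression which replaces \eqref{E:LSW} when $D$ has holes. For one hole he obtained a partial differential equation, a stochastic representation, and the rate of decay in thin annuli. We answer the question for every number of holes.

Let $D$ have $n\ge1$ holes, none of which is a single point. Now let $\varphi:\HH\to D$ be a universal covering map, with covering group $\Gamma$ and limit set $\Lambda\subset\hat\RR$, and fix $y$ with $\varphi(y)=b$. For $S\subset\{1,\dots,n\}$ take a simple curve in $D$ from $a$ to $b$ which has exactly the holes in $S$ on its left. Lift it so that it ends at $y$, and call its starting point $x_S$. We show in Theorem \ref{T:main} that
\begin{multline}\label{E:main}
P_{\UU,a\to b}\{\gamma\subset D,\text{ and $S$ is the set of holes to the left of }\gamma\}\\
=\left|\frac{(a-b)^2}{\varphi'(x_S)\varphi'(y)}\right|^{5/8}G(x_S,y),
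\end{multline}
where $G$ is defined as follows.

Join the holes to the outer boundary by disjoint cuts $\sigma_1,\dots,\sigma_n$ which avoid $b$. The lift of the cut domain adjacent to $y$ borders one component $I_i$ of $\hat\RR\setminus\Lambda$ over the $i$th hole, and two of its sides are lifts of $\sigma_i$ ending on $I_i$. Order these two by the orientation of $\RR$. Let $A_i\in\Gamma$ map the first to the second, and let $L_i$ be the Jordan curve formed by the second and its mirror image. The $A_i$ generate $\Gamma$ freely. In the Cayley tree of $\Gamma$ we attach
\begin{itemize}
\item to the vertex $1$, charges $-3/2$ at $x$ and $5/2$ at $y$;
\item to the edge $[1,A_i]$, charges $3$ at $u_i$, $-2$ at $s_i$, and $-2$ at $s_i'$.
\end{itemize}
List these points as $z_j$ and their charges as $\alpha_j$, and let $e_j$ be the vertex or edge to which $z_j$ is attached. Put
\[
[z,w]_A=\frac{z-Aw}{\sqrt{A'(w)}},\qquad Z=\prod_{\ell}\prod_{m=1}^\infty(1-e^{-m\ell}),
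\]
where $\ell$ runs over the lengths of the unoriented primitive closed hyperbolic geodesics of $D$. Define
\begin{equation}\label{E:Psi}
\Psi=\frac1Z\lim_{N\to\infty}\prod_{j,k,A}[z_j,z_k]_A^{\alpha_j\alpha_k/6}.
\end{equation}
The product is over all triples for which $e_j$ and $Ae_k$ lie on a common path of length $N$, except those with $j=k$ and $A=1$. Then, with Euler's beta function $\mathrm B$,
\begin{equation}\label{E:G}
G(x,y)=c_0^{-n}\int^*\Psi\,\prod_{i=1}^n du_i\,ds_i\,ds_i',\qquad
c_0=-4\sqrt3\,\pi\,\mathrm B(\tfrac13,\tfrac13).
\end{equation}
The variable $u_i$ runs over $I_i$. The variables $s_i,s_i'$ run in the same direction over two nearby copies of $L_i$ which meet only at their common starting point, a point over the outer boundary. We use the branch of $\Psi$ which is positive when $s_i,s_i'\in I_i$ for all $i$. The star refers to the rule \eqref{E:star} for the double poles at which the contours cross.

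Summing \eqref{E:main} over $S$ gives, up to the factor $|a-b|^{-5/4}$, the partition function of $\SLE_{8/3}$ in $D$ in the sense of Lawler \cite{Lawler}. In the annulus, such partition functions were studied through differential equations by Lawler and by Zhan \cite{Zhan}, and Byun, Kang, and Tak \cite{BKT} found contour integrals which solve these equations. Ang, Remy, and Sun \cite{ARS} proved Cardy's formula for the $\SLE_{8/3}$ loop in an annulus. In higher connectivity the case $\kappa=2$ is given by the Poisson kernel. Aru and Bordereau \cite{AB} treat $\kappa=4$ by means of the free field, and give a probabilistic representation for $8/3<\kappa\le4$. Alberts, Byun, and Kang \cite{ABK} construct Coulomb gas local martingales for variants of SLE in multiply connected domains. When the holes are points, the passage probabilities of $\SLE_{8/3}$ were found for one point in \cite{Schramm}, for two in \cite{SC,BV}, and predicted for more in \cite{Alekseev}. We know of no earlier formula, proved or conjectured, for two or more holes of positive size.

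The ingredients of \eqref{E:G} come from conformal field theory. The product $\Psi$ is a version of the correlation function of a free boson with background charge in Schottky coordinates \cite{DiV}, and $3$ and $-2$ are the two screening charges of Dotsenko and Fateev \cite{DF}. Lemma \ref{L:three} is a form of Felder's nilpotency relation \cite{Felder}, which was applied to minimal models in higher genus in \cite{FLMS,FS}. Our choice of contours was also guided by the homological model of De Renzi and Martel \cite{DRM}. We use none of these results in the proofs.

That an integral of this kind gives a local martingale is a computation. The difficulty lies in its boundary behavior. The curve crosses the cuts and winds among the holes, so we must show that $G$ does not depend on the cuts, and we must bound it in all the ways in which the slit domain can degenerate. A direct estimate of the integrand gives only the exponent $1/8$. The exponent $5/8$ is the result of a cancellation.

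In Section \ref{S:gas} we collect the properties of $\Psi$. In Section \ref{S:cover} we lift the Loewner equation to the universal cover and derive a differential equation for $\Psi$. Section \ref{S:screen} gives the rules for moving contours, and Section \ref{S:size} estimates $\Psi$ in thin domains. In Section \ref{S:cuts} we evaluate the integral when the endpoints coincide, and deduce that $G$ is independent of the cuts. Section \ref{S:bound} contains the uniform bound. We prove \eqref{E:main} in Section \ref{S:main}.

\section{A Coulomb gas on the Cayley tree}\label{S:gas}

Let $\Omega=\hat\CC\setminus\Lambda$. Then $\Gamma$ is a Schottky group and $\Sigma=\Omega/\Gamma$ is the double of $D$. All our formulas are M\"obius covariant, so we may assume that $\infty\in\Omega$ lies on none of the orbits under discussion. By \cite{Beardon}, $\sum_A|A'(z)|^\theta$ converges for some $\theta<1$. Since $|A'(z)|$ decays exponentially in the word length, the chain rule shows that $\sum_A|A'(z)|$ converges uniformly when the generators vary in a small complex neighborhood. This justifies the termwise differentiations below.

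Write $(z)$ for a unit charge at $z$. We allow arbitrary real divisors $\dd_0,\dots,\dd_n$ on $\Omega$, where $\dd_0$ has degree $1$ and the others have degree $-1$. Vertices and edges of the Cayley tree are called \emph{cells}. The vertex $A$ carries $A\dd_0$, and the edge $[A,AA_i]$ carries $A\dd_i$. The total divisor $\dd(T)$ of a finite subtree $T$ has degree $1$. A vertex and an adjacent edge together carry a divisor of degree $0$, which we call a \emph{dipole}.

Group the factors in \eqref{E:Psi} according to the shortest path containing the two cells. If this path has length at least $2$, its factors are the interactions between the dipoles at its two ends. For the path from $1$ to $A$ they form a product of powers of cross ratios, which is $1+O(|A'(y)|)$. Hence the limit exists. It is a multivalued holomorphic function, with single-valued modulus, of points $z_j$ having distinct projections to $\Sigma$. Each $z_j$ interacts with a total charge $1-\alpha_j$. Therefore $\Psi$ transforms under M\"obius maps as a differential of weight $h(\alpha_j)$ in $z_j$, where
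\[
h(\alpha)=\frac{\alpha(\alpha-1)}6.
\]
Note that $h(3)=h(-2)=1$, $h(-\frac32)=h(\frac52)=\frac58$, and $h(1)=0$.

A subtree grows by the addition of dipoles, so the limit
\[
J(z)=\lim_T\sum_{w\in\dd(T)}\frac{\alpha_w}{z-w}
\]
exists as $T$ exhausts the tree. For the same reason, the charge of $\dd(T)$ on one side of a Jordan curve in $\Omega$ which avoids the charges is eventually constant. We call it the \emph{flux} on that side. It is $\Gamma$-invariant, and the fluxes on the two sides add up to $1$.

It is useful to measure $\Psi$ in an invariant metric $\rho(z)|dz|$, the Thurston metric of $\Omega$. Let $\mathcal N\subset\HH$ be the hyperbolic convex hull of $\Lambda$. On $\mathcal N$ and its mirror image put $\rho=1/|\Im z|$. The rest of $\Omega$ consists of the disks which have the components of $\hat\RR\setminus\Lambda$ as diameters. In a coordinate in which the component is $(0,\infty)$, put $\rho=1/|z|$ on $\{\Re z>0\}$. Set
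\[
\{z,w\}=|z-w|\sqrt{\rho(z)\rho(w)},\qquad\langle(z),(w)\rangle=\log\{z,w\},
\]
with $\langle(z),(z)\rangle=0$, and extend the pairing bilinearly. Then $\|\Psi\|=|\Psi|\prod_j\rho(z_j)^{-h(\alpha_j)}$ satisfies
\begin{equation}\label{E:norm}
\log\|\Psi\|=-\log Z+\frac16\lim_{N\to\infty}\sum_{i=0}^n\langle\dd_i,\dd(T_{N,i})\rangle,
\end{equation}
where $T_{N,i}$ is the union of the paths of length $N$ through the cell of $\dd_i$. We use \eqref{E:norm} also when several points have the same projection to $\Sigma$. They then count as a single charge. This is the limit of the general case after the singular factors are removed.

Let $[B]\in\ZZ^n$ be the class of $B$ in the abelianization of $\Gamma$. For $p\in\RR^n$, let $\mathcal E(p)$ be the Dirichlet integral of the harmonic function on $D$ which equals $p_i$ on the $i$th hole and $0$ on the outer boundary.

\begin{lemma}\label{L:basic}
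(i) With $J_j(z)=J(z)-\alpha_j/(z-z_j)$, we have
\[
\partial_{z_j}\log\Psi=\tfrac13\alpha_jJ_j(z_j).
\]
If $z_j$ goes once counterclockwise around a Jordan curve which is disjoint from its translates and encloses the flux $\beta$, then $\log\Psi$ increases by $2\pi i\alpha_j\beta/3$.

(ii) If a divisor $\ee$ of degree $0$ is added to any one of $\dd_0,\dots,\dd_n$, then $\log\|\Psi\|$ increases by
\[
\frac13\lim_T\langle\ee,\dd(T)\rangle+\frac16\sum_A\langle\ee,A\ee\rangle.
\]

(iii) If $\ee=\sum_k q_k((B_kw_k)-(w_k))$ with $B_k\in\Gamma$, this increment depends only on $p=\sum q_k[B_k]$. It equals a linear function of $p$ minus $\frac\pi6\mathcal E(p)$.

(iv) The function $J$ is determined by the projection of the charges to $\Sigma$ and the fluxes of the doubled cuts in any one system of cuts. In particular it does not otherwise depend on the generators.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{E:Psi} and $[z,w]_A=\pm[w,z]_{A^{-1}}$. For the second statement, note that the winding number of $[z,z]_A$ is the sum of the winding numbers in its two arguments. Part (ii) follows by expanding \eqref{E:norm}.

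For (iii), let $V(z)$ be either $\lim_T\langle(z)-(z_0),\dd(T)\rangle$ or $\sum_A\langle(z)-(z_0),A\ee\rangle$. By invariance, $V(Bz)-V(z)$ does not depend on $z$, so it is additive in $B$. Thus the first term in (ii) is linear in $p$ and the second is a quadratic form in $p$. To compute the latter, take $\ee=\sum p_i((A_iy)-(y))$. The poles cancel, and the second function $V$ is $\Re\int\omega$ for a holomorphic differential $\omega$ on $\Sigma$. It is real on $\RR$, and its period along $L_i$, oriented as the boundary of the side containing $A_iy$, is $2\pi ip_i$. So $\Im\int\omega$ is, up to sign, $\pi$ times the harmonic function above. Riemann's bilinear relation gives $\sum p_i\Re\int_y^{A_iy}\omega=-\pi\mathcal E(p)$.

Finally, $\deg\dd(T)=1$ implies $J(Bz)B'(z)=J(z)+B''(z)/(2B'(z))$. Two functions $J$ with the data in (iv) therefore differ by a holomorphic differential on $\Sigma$ whose periods along the doubled cuts vanish. Such a differential is zero.
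\end{proof}

\begin{remark}\label{R:neutral}
Consider a part of $D$ bounded by crosscuts which contains the $k$th hole and its cut. Suppose that its double contains the projection of $\dd_k$. Open the double along the cuts it contains, and lift it to $\Omega$. The two boundary curves over $\sigma_k$ are equivalent under $\Gamma$, with the sides reversed, so the fluxes behind them add up to $1$. This cancels the degree of $\dd_k$. Thus \emph{a hole with its cut and its charges is neutral}, and can be ignored when fluxes are added up.
\end{remark}

\section{SLE viewed in the universal cover}\label{S:cover}

For real $\xi\in\Omega$ let
\[
v_\xi(z)=\sum_{A\in\Gamma}\frac{A'(\xi)^2}{z-A\xi},\qquad\hat v_\xi(z)=v_\xi(z)-\frac1{z-\xi}.
\]
One sees term by term that $v_\xi(Bz)/B'(z)-v_\xi(z)$ is a quadratic polynomial for $B\in\Gamma$. Hence $\delta_\xi B=v_\xi\circ B-B'v_\xi$ is an infinitesimal deformation of $\Gamma$, and we let $\delta_\xi$ act as a derivation on functions of the generators. If $z$ moves with velocity $v_\xi(z)$ during this deformation, then $Bz$ moves with velocity $v_\xi(Bz)$.

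Let $K\subset\HH$ be a union of $n$ disjoint closed disks. Let $g_t$ solve $\partial_tg_t=2/(g_t-W_t)$ with $W$ continuous, up to the time at which the hull reaches $K$. Let $\varphi_t:\HH\to\HH\setminus g_t(K)$ be covering maps with groups $\Gamma_t$. Write $\psi_t$ for a local inverse of $\varphi_t$ near $W_t$, and $x_t=\psi_t(W_t)$. For Loewner equations on the universal cover see also \cite{Tsai}.

\begin{lemma}\label{L:loewner}
Locally in time, $\varphi_t$ can be chosen $C^1$ in $t$ and such that every branch $f_t$ of $\varphi_t^{-1}\circ g_t$ satisfies
\[
\partial_tf_t=2\psi_t'(W_t)^2\,v_{x_t}(f_t).
\]
The group then moves with velocity $2\psi_t'(W_t)^2\delta_{x_t}$.
\end{lemma}

\begin{proof}
Fix $t_0$. Let $\eta$ be a smooth cutoff, symmetric in $\RR$, which equals $1$ near $W_{t_0}$ and is supported in a small disk. Put $Y_t(z)=2/(z-W_t)$. For $t$ near $t_0$, the flow $\Phi_t$ of $(1-\eta)Y_t$ carries $\HH\setminus g_{t_0}(K)$ onto $\HH\setminus g_t(K)$. Lift its Beltrami coefficient to $\HH$ and reflect it. By \cite{AhlforsBers}, the normalized solution $w_t$ of the Beltrami equation is $C^1$ in $t$. We take $\varphi_t=\Phi_t\circ\varphi_{t_0}\circ w_t^{-1}$.

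The velocity field $X_t$ of $w_t$ satisfies $\bar\partial X_t=\varphi_t^*\bar\partial((1-\eta)Y_t)$ on the sphere, and the velocity field of $f_t$ is $X_t+\varphi_t^*(\eta Y_t)$. The second summand is a sum of disjointly supported fields, convergent in $L^1$. The total field thus has the same distributional $\bar\partial$-derivative as $2\psi_t'(W_t)^2v_{x_t}$. The difference is a real quadratic polynomial, which we remove by composing with a M\"obius flow. Comparing two branches of $f_t$ gives the last statement.
\end{proof}

If $x$ is a real point among the $z_j$, with charge $\alpha$, put
\[
\mathcal L_x=\delta_x+\hat v_x(x)\partial_x+h(\alpha)\hat v_x'(x)+\sum_{z_j\ne x}\bigl(v_x(z_j)\partial_{z_j}+h(\alpha_j)v_x'(z_j)\bigr).
\]

\begin{proposition}\label{P:BPZ}
If $\alpha=-3/2$ or $\alpha=1$, then
\begin{equation}\label{E:BPZ}
\frac3{2\alpha^2}\,\partial_x^2\Psi+\mathcal L_x\Psi=0.
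\end{equation}
\end{proposition}

\begin{proof}
Let $\Theta(\xi)=\sum_{A\ne1}A'(\xi)/(\xi-A\xi)^2$ and $v=v_\xi$. We first prove the Ward identity
\begin{multline}\label{E:ward}
\Bigl(\delta_\xi+\sum_jv(z_j)\partial_{z_j}\Bigr)\log\Psi+\sum_jh(\alpha_j)v'(z_j)\\
=-\frac16\bigl(J(\xi)^2+J'(\xi)\bigr)-\frac12\Theta(\xi).
\end{multline}
Put $q_{z,w}(\xi)=((\xi-z)^{-1}-(\xi-w)^{-1})^2$. This is a M\"obius covariant quadratic differential in $\xi$, and
\[
\frac{v(z)-v(w)}{z-w}-\frac{v'(z)+v'(w)}2=\frac12\sum_Bq_{Bz,Bw}(\xi).
\]
The derivative of $\log[z_j,z_k]_A$ is this expression at $(z_j,Az_k)$, plus $\frac12(v'(z_j)+v'(z_k))$. The latter terms cancel $\sum h(\alpha_j)v'(z_j)$. The sum over $B$ turns the sum over paths modulo $\Gamma$ into a sum over all paths. It converges absolutely, because a path of length at least $2$ contributes a constant times the product of the contributions of its two dipoles to $J(\xi)$. The paths in a subtree $T$ contribute
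\[
\frac1{12}\sum_{z,w\in\dd(T)}\alpha_z\alpha_wq_{z,w}(\xi)=\frac16\sum_w\frac{\alpha_w}{(\xi-w)^2}-\frac16\Bigl(\sum_w\frac{\alpha_w}{\xi-w}\Bigr)^2,
\]
which tends to $-\frac16(J^2+J')$.

It remains to show that $\delta_\xi\log Z=\Theta/2$; compare \cite{MT}. Let $B$ be primitive, with fixed points $p,p'$ and translation length $\ell$. Then Gardiner's formula
\[
\delta_\xi\ell=\sum_{A\in\Gamma/\langle B\rangle}q_{Ap,Ap'}(\xi)
\]
holds. Indeed, if $Bz=e^\ell z$, the part of $v$ with poles on the $B$-orbit of $\zeta=A\xi$ is, modulo quadratic polynomials,
\[
\frac{A'(\xi)^2}{\zeta^2}\,z\sum_{k\in\ZZ}\Bigl(\frac{e^{k\ell}\zeta}{z-e^{k\ell}\zeta}+1_{k>0}\Bigr).
\]
Its contribution to $\delta_\xi\ell=v(Bz)/(Bz)-v(z)/z$ telescopes to $A'(\xi)^2/\zeta^2$. The term of $B^{\pm m}$ in $\Theta$ is $q_{p,p'}(\xi)/(4\sinh^2(m\ell/2))$. Hence
\[
\frac\Theta2=\sum_\ell\sum_{m\ge1}\frac{\delta_\xi\ell}{4\sinh^2(m\ell/2)}=-\delta_\xi\sum_\ell\sum_{m\ge1}\frac1{m(e^{m\ell}-1)}=\delta_\xi\log Z.
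\]
This proves \eqref{E:ward}.

Now write $J(\xi)=\alpha/(\xi-x)+b_0+b_1(\xi-x)+\cdots$. As $\xi\to x$, the poles on the two sides of \eqref{E:ward} agree by Lemma \ref{L:basic}(i), and what remains is
\[
\mathcal L_x\Psi/\Psi=-\tfrac16\bigl(b_0^2+(2\alpha+1)b_1\bigr)-\tfrac12\Theta(x).
\]
The translates of $x$ move with $x$, so $\partial_xb_0=b_1+\alpha\Theta(x)$. Therefore
\[
\partial_x^2\Psi/\Psi=\tfrac19\alpha^2b_0^2+\tfrac13\alpha\bigl(b_1+\alpha\Theta(x)\bigr).
\]
Equation \eqref{E:BPZ} follows if $\alpha(2\alpha+1)=3$.
\end{proof}

Choose also a local inverse of $\varphi_t$ near $\infty$, again written $\psi_t$. Let $y_t=\psi_t(\infty)$, and let $\psi_t'(\infty)$ be the derivative in the coordinate $-1/z$.

\begin{corollary}\label{C:mart}
Let $G(\Gamma;x,y)$ be smooth and M\"obius covariant of weight $5/8$ in $x$ and $y$, and suppose that $\frac23\partial_x^2G+\mathcal L_xG=0$. If $W$ is $\sqrt{8/3}$ times a Brownian motion, then
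\begin{equation}\label{E:M}
M_t=\bigl[\psi_t'(W_t)\psi_t'(\infty)\bigr]^{5/8}G(\Gamma_t;x_t,y_t)
\end{equation}
is a local martingale until the curve hits $K$.
\end{corollary}

\begin{proof}
By Lemma \ref{L:loewner},
\[
\partial_t\psi_t(z)=2\psi_t'(W_t)^2v_{x_t}(\psi_t(z))-\frac{2\psi_t'(z)}{z-W_t}.
\]
Taylor expansion at $z=W_t$ gives
\[
\partial_t\psi=-3\psi''+2\psi'^2\hat v_x(x),\qquad
\partial_t\psi'=\frac{\psi''^2}{2\psi'}-\frac43\psi'''+2\psi'^3\hat v_x'(x).
\]
By It\^o's formula,
\begin{align*}
dx&=\psi'\,dW-\tfrac53\psi''\,dt+2\psi'^2\hat v_x(x)\,dt,\\
d(\psi'^{5/8})/\psi'^{5/8}&=\tfrac58(\psi''/\psi')\,dW+\tfrac54\psi'^2\hat v_x'(x)\,dt.
\end{align*}
The cross variation cancels the term $-\frac53\psi''$. The motion of $\Gamma_t$, $y_t$ and $\psi_t'(\infty)$ is given by Lemma \ref{L:loewner}. Altogether the drift of $M$ is a multiple of $\frac43\partial_x^2G+2\mathcal L_xG$.
\end{proof}

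\section{Screening integrals}\label{S:screen}

From now on $\dd_i=3(u_i)-2(s_i)-2(s_i')$ for $i\ge1$, and $u_i\in I_i$. When charges $\alpha$ and $\alpha'$ meet on $\Sigma$, the local exponent of $\Psi$ is $\alpha\alpha'/3$. A variable $s$ of charge $-2$ thus has a branch point of exponent $4/3$ at each other such variable, a branch point at $y$, a simple zero at $x$, and a double pole at each $u=u_i$.

Near such a pole use the same local coordinate of $\Sigma$ for $u$ and $s$, and write $\Psi=R(u,s)/(u-s)^2$. Then $R_0(u)=R(u,u)$ is the function $\Psi$ for the merged charge $1$. By Lemma \ref{L:basic}(i), $\partial_sR=-\frac23\partial_uR$ on the diagonal, so
\begin{equation}\label{E:res}
\operatorname*{Res}_{s=u}\Psi=-2R_0'(u).
\end{equation}
If the path of $s$ crosses that of $u$ transversally at $p\in\Sigma$, we define
\begin{equation}\label{E:star}
\int^*\frac{R(u,s)}{(u-s)^2}\,du\,ds=\int\Bigl(\int\frac{R(u,s)}{(u-s)^2}\,ds\Bigr)du\pm4\pi iR(p,p),
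\end{equation}
with the plus sign if $s$ passes from the lower to the upper half-plane. The inner integral is bounded near $u=p$. The right side does not depend on the coordinate, and it is a distribution applied to $R$.

Different variables $s$ will always cross the boundaries of the holes at different points. Poles which occur simultaneously then involve disjoint pairs of variables, and $\int^*$ is defined by tensor products of \eqref{E:star} and a partition of unity. By Lemma \ref{L:basic}(iii), replacing each $u_i$ by $A_i^{m_i}u_i$ multiplies $\|\Psi\|$ by a decaying Gaussian in $m\in\ZZ^n$. So the integrals over the $I_i$ converge.

The variables $s_i,s_i'$ run over a \emph{lens}. This is a pair of piecewise smooth Jordan curves $L,L'$ in $\Omega$ which meet only at their starting point, the \emph{tip}, and bound a pinched annulus that embeds in $\Sigma$. On $\Sigma$, the closed lenses are to be disjoint and avoid $b$, and the tips are to avoid the boundaries of the holes. We also require that
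\begin{equation}\label{E:flux}
\text{the flux on either side of each lens lies in }1+\tfrac32\ZZ.
\end{equation}
The lenses in \eqref{E:G} satisfy \eqref{E:flux}. Indeed, if $x$ and the $u_k$ lie in the fundamental domain of $y$, the charges beyond $L_i$ are those of a subtree, so their sum is $1$. On the other side the sum is $4$. Moving $x$ or $u_k$ changes fluxes by multiples of $3/2$.

Besides $G$ we need, for $B\in\Gamma$, the integral $U_B$ given by \eqref{E:G} with
\[
\dd_0=(y)+\tfrac32\bigl((w)-(Bw)\bigr).
\]
It does not depend on $w$, by Lemma \ref{L:basic}(iii), and
\begin{equation}\label{E:fusion}
\lim_{x\to By}\bigl|[x,y]_B\bigr|^{5/4}G(x,y)=U_B.
\end{equation}
We also allow complex $x\in\Omega$, not over $b$ or the boundary of a hole. Then $G$ is locally holomorphic in $x$ and is defined up to a constant of modulus one.

\begin{lemma}\label{L:cauchy}
(i) Let $O$ be a region on which $\Psi$ is single-valued in a variable $s$ of charge $-2$, with no singularities other than the poles \eqref{E:res}. Then $\int^*\Psi=0$ when $s$ runs over $\partial O$.

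(ii) The integral $\int^*\Psi$ is invariant under isotopies of the lenses.
\end{lemma}

\begin{proof}
Let $(p,p')$ be an interval in which $O$ meets the boundary of a hole. By \eqref{E:res}, the residues contribute $-4\pi i(R_0(p')-R_0(p))$ after integration in $u$. The last terms of \eqref{E:star} at $p$ and $p'$ cancel this. That proves (i), and also (ii) for isotopies which fix the tips.

Choose a coordinate in which the lens separates $0$ from $\infty$, with $L$ the inner curve, and orient the curves counterclockwise. Put
\[
\chi(s,s')=(s'/s)^{2/3}(1-s/s')^{4/3}.
\]
By \eqref{E:flux} and Lemma \ref{L:basic}(i), $\Psi/\chi$ is a single-valued symmetric function of $s,s'$ near the lens. If both curves collapse onto the unit circle, then
\begin{equation}\label{E:phase}
\chi(s,s')=e^{\pm2\pi i/3}|s-s'|^{4/3},
\end{equation}
with the plus sign when $s'$ is ahead of $s$. By continuity the same holds on any other curve, with another symmetric function in place of $|s-s'|^{4/3}$.

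The derivative of the integral with respect to the tip consists of four boundary terms. In each, one variable is at the start or the end of its path, and the other is integrated over $L$ or $L'$. By (i) it does not matter which of the two curves is used. The terms with $s$ at the start and with $s'$ at the end have the same phase in \eqref{E:phase} and opposite signs. So do the other two terms. Hence the derivative is zero.
\end{proof}

\begin{lemma}\label{L:three}
Let a third variable $s''$ of charge $-2$ run over a closed curve next to a translate of a lens, on either side. Then $\Psi$ is single-valued along this curve, and $\int^*\Psi=0$.
\end{lemma}

\begin{proof}
By \eqref{E:flux}, the flux of the curve on the side of the lens lies in $1-4+\frac32\ZZ=\frac32\ZZ$. This gives the first statement.

Translate the variables of the lens so that all three lie in one annulus, and call them $w_1,w_2,w_3$ from the inside out. Exchanging two of them changes the total divisor by a divisor as in Lemma \ref{L:basic}(iii) with $p=0$. By parts (ii) and (iii) of that lemma, $\|\Psi\|$ is symmetric. Hence, on the annulus cut open at the tip,
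\[
\Psi=f\prod_{k<l}\chi(w_k,w_l)
\]
with $f$ meromorphic and $|f|$ symmetric. As $f$ does not vanish identically on a diagonal, $f$ is symmetric.

Start all three curves at the tip. Collapse them onto one curve, except in disks of radius $\varepsilon$ about the points where this curve crosses the boundary of a hole. In each such disk keep three arcs with common endpoints, forming a fixed figure scaled by $\varepsilon$. The integral is unchanged, by Lemma \ref{L:cauchy}(i) and the continuity of $\chi$.

Consider the part of the integral in which no disk contains two variables. Within a disk, a single variable may be moved to the middle arc. By \eqref{E:phase}, the six orders of the variables along the curve then contribute the factor $2+2e^{2\pi i/3}+2e^{-2\pi i/3}=0$.

If a disk contains exactly two variables, they may be moved to two fixed arcs. The three choices of the remaining variable contribute the factor $e^{4\pi i/3}+1+e^{-4\pi i/3}=0$.

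There remains the part with all three variables in one disk. When $u$ is nearby, the integrand is a bounded holomorphic function times
\[
\prod_{k<l}(w_k-w_l)^{4/3}\prod_k(u-w_k)^{-2}.
\]
Scaling the four variables shows that this part is $O(\varepsilon^{4-6+4})$. Let $\varepsilon\to0$.
\end{proof}

We say that $\tilde\sigma_i$ arises by \emph{sliding} $\sigma_i$ over the $k$th hole if the two cuts agree near the $i$th hole, and the region between them contains the $k$th hole and its cut, meets no other hole or cut, and does not border $b$.

\begin{corollary}\label{C:slide}
The integral $\int^*\Psi$ does not change if the lens along $\sigma_i$ is replaced by a lens along $\tilde\sigma_i$, with the same lift and the same branch of $\Psi$ near $I_i$.

This and Lemma \ref{L:cauchy}(ii) remain true if some of the $u_l$ are restricted to half-lines, provided that on $\Sigma$ no endpoint is swept over.
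\end{corollary}

\begin{proof}
Move the tip into the part which the two lenses have in common. Then push the two curves across, one at a time. The region which each must cross is a disk with two holes, and these holes are bounded by translates of the $k$th lens. By Lemma \ref{L:cauchy}(i), the change is a sum of two integrals which vanish by Lemma \ref{L:three}. The proofs use the integration in $u_l$ only near the region swept over.
\end{proof}

\begin{proposition}\label{P:PDE}
The functions $G$ and $U_B$ are real analytic in the generators and in $x,y$, and
\[
\tfrac23\partial_x^2G+\mathcal L_xG=0,\qquad\tfrac32\partial_y^2U_B+\hat v_y(y)\partial_yU_B+\delta_yU_B=0.
\]
\end{proposition}

\begin{proof}
For each $i$ use a coordinate in which $A_i$ is a dilation, and keep the $i$th lens fixed in it. Write $u_i=A_i^{m_i}u_i^0$, with $u_i^0$ in a fundamental interval containing the crossings. The poles then do not move. Each term is analytic in the parameters, and the sum over $m$ has locally uniform Gaussian decay.

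For the first equation, choose lenses which avoid $x$ on $\Sigma$. Realize the domain as $\HH\setminus K$ by Koebe's circle domain theorem, and apply Lemma \ref{L:loewner} with constant $W$. The maps $f_t\circ f_0^{-1}$ are conformal near the contours, real, and equivariant. So they carry the contours and the rule \eqref{E:star} for $\Gamma_0$ to those for $\Gamma_t$. Change variables by these maps and differentiate at $t=0$. This shows that $\delta_x$, applied to $G$, acts under the integral sign as
\[
\delta_x+\sum\bigl(v_x(z_j)\partial_{z_j}+v_x'(z_j)\bigr),
\]
where the sum is over the integration variables. These have weight $1$, so \eqref{E:BPZ} gives the equation. The second equation follows in the same way from the case $\alpha=1$.
\end{proof}

\section{Asymptotic behavior of the integrand}\label{S:size}

In this section all closed geodesics of $D$ have length at least $\ell_0>0$. We write $\lesssim$ and $\asymp$ for inequalities up to constant factors, $d$ for hyperbolic distance, and $\dist$ for $\rho$-distance.

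The core $\mathcal N/\Gamma$ has area $2\pi(n-1)$, and disks of radius $\ell_0/2$ embed in $D$. Placing disjoint disks along a shortest segment to the boundary of the core shows that every point of $\mathcal N$ is within a distance $r_0=r_0(n,\ell_0)$ of $\partial\mathcal N$. It follows that
\begin{equation}\label{E:poincare}
\sum_Ae^{-d(p,Ap')}\lesssim1,\qquad p,p'\in\mathcal N.
\end{equation}
Indeed, take a segment of $\partial\mathcal N$ of length $\min(1,\ell_0)$ near $p'$. The real interval $I$ which projects onto it has harmonic measure $\gtrsim1$ from $p'$. Its translates are disjoint, and by Harnack's inequality $AI$ has harmonic measure $\gtrsim e^{-d(p,Ap')}$ from $p$.

For $z\in\Omega$ let $z^\circ\in\mathcal N$ be the nearest point projection of $z$ or $\bar z$. Then
\begin{equation}\label{E:bracket}
\{z,w\}\asymp e^{d(z^\circ,w^\circ)/2}\min(1,\dist(z,w)).
\end{equation}
To see this, normalize so that $z^\circ=i$ and $w^\circ=ie^d$. If $d\ge1$, convexity gives $|z|\le1$ and $|w|\ge e^d$, while $\rho(z)\asymp1$ and $\rho(w)\asymp e^d/|w|^2$. If $d\le1$, then $\rho$ is comparable to the spherical metric within unit distance of $z$ and $w$.

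The points of $\mathcal N$ with more than one nearest point on $\partial\mathcal N$ form a tree $\mathsf T$; compare \cite{BE}. For $n=1$ we take $\mathsf T=\mathcal N$, a geodesic with two sides. From each point of $\mathsf T$ draw the geodesic rays which leave $\mathcal N$ perpendicularly at these nearest points, and add their mirror images. We call the resulting set a \emph{leaf}. The leaves partition $\Omega$, and those through interior points of edges are Jordan curves.

The leaves through one edge cut out two segments of equal length on $\partial\mathcal N$. We take this as the length of the edge. So $\Omega$ projects onto a metric tree $\mathsf T$, and $\Sigma$ onto a metric graph $\mathsf G=\mathsf T/\Gamma$ with boundedly many edges. The domain $D$ is a union of strips of bounded $\rho$-width, one for each edge. We may add boundedly many vertices, and we always add the images of $x$ and $y$.

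Call a sequence of domains \emph{regular} if its ribbon graphs, with their marked points and generators, are all isomorphic, and if the length of each edge either stays bounded or tends to infinity. The strip of an edge of the second kind, shortened by one unit at each end, is a \emph{neck}. If $\beta$ denotes the flux of a leaf, put
\[
E=\int_{\text{necks}}h(\beta),
\]
where the integral is with respect to length on $\mathsf G$. The side on which $\beta$ is taken does not matter, since $h(\beta)=h(1-\beta)$.

\begin{lemma}\label{L:size}
Consider a regular sequence and fixed charges. If all $z_j$ lie over a fixed finite subtree of $\mathsf T$, then, uniformly,
\[
\|\Psi\|\asymp e^{-E}\,\Pi,\qquad\Pi=\prod_{j<k}\min\bigl(1,\dist_\Sigma(z_j,z_k)\bigr)^{\alpha_j\alpha_k/3},
\]
where coinciding pairs are omitted.
\end{lemma}

\begin{proof}
A geodesic in $\mathcal N$ passes within $r_0$ of every vertex whose leaf it crosses. This has three consequences.
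\begin{itemize}
\item Over a fixed finite subtree, $d(z^\circ,w^\circ)=d_{\mathsf T}(z,w)+O(1)$.
\item Each closed geodesic of length $\ell$ is represented by some $A$ with $d(p,Ap)\le\ell+2r_0$, where $p$ is one of boundedly many vertices. So $Z\asymp1$ by \eqref{E:poincare}.
\item Two vertices at bounded hyperbolic distance have boundedly many vertices between them, again by \eqref{E:poincare}.
\end{itemize}

Consider the path from $1$ to $A$ in the Cayley tree. Its two dipoles lie over $\mathsf T_1$ and $A\mathsf T_1$, for a fixed finite subtree $\mathsf T_1$. For $A$ outside a fixed finite set, these subtrees are disjoint, and their closest vertices $p,Ap'$ are at a distance $d$ larger than any prescribed constant. Normalize so that $p=i$ and $Ap'=ie^d$. The rays of the leaf through $p$ leave $\mathcal N$ perpendicularly within distance $r_0$, whereas the segment $[i,ie^d]$ stays in $\mathcal N$. So the angles between these rays and the segment are bounded below. The first dipole therefore lies in $\{|z|\lesssim1\}$, and likewise the second lies in $\{|z|\gtrsim e^d\}$. The path contributes $O(e^{-d})$ to $\log\|\Psi\|$. By \eqref{E:poincare}, all these paths together contribute $O(1)$.

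For the finitely many other paths use \eqref{E:bracket}. It gives $\log\Pi+O(1)$, plus the sum in \eqref{E:norm} with $\log\{z,w\}$ replaced by $\frac12d_{\mathsf T}(z,w)$. In this last sum we may restore the paths treated before, as they contribute zero. Now $d_{\mathsf T}(z,w)$ is the measure of the set of leaves separating $z$ from $w$. Summing over paths modulo $\Gamma$ and integrating over $\mathsf T$ is the same as integrating over $\mathsf G$ and summing over all paths. For a given leaf, the paths in a large subtree contribute $\frac16\beta(1-\beta)=-h(\beta)$. Outside the necks the integral of $h(\beta)$ is bounded.
\end{proof}

Call the lenses \emph{tame} if they lie over a fixed finite subtree, have bounded $\rho$-length, and for some $c>0$
\begin{itemize}
\item stay at distance at least $c$ from $b$ and from the necks;
\item meet the $c$-neighborhood of the boundaries of the holes only in perpendicular segments at mutual distance at least $c$.
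\end{itemize}
Then $E$ does not depend on $s_i,s_i'$. Write $u_i=A_i^{m_i}u_i^0$ as before. Split $m=(m',m'')$, where $m'$ belongs to the holes which border a neck.

\begin{corollary}\label{C:size}
Suppose that the sequence is regular, the lenses are tame, and $\mathcal E(p)\gtrsim|p|^2$. Suppose that $x$ lies over a fixed finite subtree, at distance $\gtrsim1$ from the boundaries of the holes. Then for some $c,C>0$,
\begin{multline}\label{E:size}
(\rho(x)\rho(y))^{-5/8}\Bigl|\int^*\Psi\Bigr|\\
\lesssim\min(1,\dist_\Sigma(x,y))^{-5/4}\int e^{-E+C|m'|^2-c|m''|^2}\prod_i\rho(u_i)\,du_i.
\end{multline}
The $u_i$ may be restricted to intervals whose endpoints stay away from the lenses. The same bound, without the factors involving $x$ and $y$, holds for the integrand of $U_B$.
\end{corollary}

\begin{proof}
Fluxes are affine in $m$. By Lemma \ref{L:basic}(iii), $\log(\|\Psi\|/\Pi)+E$ is therefore a quadratic polynomial in $m$. Its coefficients are bounded, because Lemma \ref{L:size} applies for $m\in\{-1,0,1\}^n$. Since $E$ does not depend on $m''$, the part quadratic in $m''$ is $-\frac{3\pi}2\mathcal E(0,m'')$. So the polynomial is at most $C+C|m'|^2-c|m''|^2$.

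The only unbounded factors of $\Pi$ are that of the pair $x,y$ and the poles at the crossings. At a crossing, our bound controls $R$ on a complex neighborhood of fixed size, and Cauchy's estimates then control \eqref{E:star}.
\end{proof}

We will use the following observation twice. Suppose that the $i$th hole borders necks, all of which join it to the outer boundary. Its boundary has $\rho$-length $\ell\to\infty$, and all but a bounded part of it lies on necks. If $u_i$ travels a distance $r$ along $I_i$ and thereby passes the leaf $\lambda$ of $\Sigma$ exactly $k(\lambda)$ times, then
\begin{equation}\label{E:passes}
\int_{\text{necks}}k(\lambda)^2\,d\lambda\ge c\,(r+r^2/\ell)-C.
\end{equation}
This follows from $k^2\ge k$ and the Cauchy--Schwarz inequality. As $|m_i|\le r/\ell+O(1)$, the right side absorbs the term $Cm_i^2$ in \eqref{E:size}.

\section{Coinciding endpoints and change of cuts}\label{S:cuts}

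\begin{proposition}\label{P:U}
We have $U_B=1$ if $[B]\in2\ZZ^n$, and $U_B=0$ otherwise.
\end{proposition}

\begin{proof}
We first show that $U_B$ does not depend on $y$. Replace $(y)$ in $\dd_0$ by $3(y)-2(s'')$. Let $s''$ range over the region which contains $y$ and is bounded by the lenses along $L_i$ and $A_i^{-1}L_i$. Condition \eqref{E:flux} still holds. By \eqref{E:res}, integrating $s''$ over a small circle about $y$ gives $-4\pi i\,c_0^n\partial_yU_B$. By Lemmas \ref{L:cauchy}(i) and \ref{L:three}, the circle may be replaced by $2n$ curves next to the lenses, and each of these contributes zero.

By Proposition \ref{P:PDE}, it follows that $\delta_\xi U_B=0$ for all $\xi$ in an interval. These vectors span the tangent space of the Teichm\"uller space of $D$. Indeed, the real dimension $N$ of that space is the complex dimension of the space of holomorphic quadratic differentials on $\Sigma$. Choose $\xi_1,\dots,\xi_N$ in the interval so that no nonzero such differential vanishes at all of them. If $\sum c_k\delta_{\xi_k}$ is an infinitesimal conjugation, then $\sum c_kv_{\xi_k}$, minus a quadratic polynomial, is a meromorphic vector field on $\Sigma$. The residue theorem for its products with quadratic differentials gives $c_k=0$.

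Teichm\"uller space is connected, so $U_B$ is a constant. To evaluate it, fix real points $y<p_1<q_1<\dots<p_n<q_n$. Let $A_i$ translate from $p_i$ to $q_i$ by a length $\ell\to\infty$. For the $i$th triple of variables, use the coordinate in which $I_i=(0,\infty)$, $A_iz=e^\ell z$, and $y=-e^{-\ell/2}$. Take the lens with tip $-1$ whose outer curve $L'$ is the unit circle and whose inner curve $L$ crosses $I_i$ at a fixed $p<1$ close to $1$. Each hole is joined to the outer boundary by a strip of length $\ell+O(1)$. After we add a vertex at each lens, a subsequence is regular and the lenses are tame.

By Lemma \ref{L:basic}(iii), a change of $[B]$ by an element of $2\ZZ^n$ is compensated by translating the $u_i$. So we assume that $[B]\in\{0,1\}^n$. If $[B]_i=0$ and $u_i=1$, the leaves of the $i$th strip have flux $0$ on the side of the lens. After $k$ passages of $u_i$ the flux is $\pm3k$, and $h(\pm3k)\ge k^2$. By \eqref{E:passes}, the integral over $u_i$ in \eqref{E:size} converges uniformly in $\ell$. If $[B]_i=1$, these fluxes are shifted by $\pm\frac32$, and then $h\gtrsim1+k^2$. The integral over $u_i$ tends to zero in that case. Hence $U_B=0$ unless $[B]=0$.

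If $[B]=0$, we may take $B=1$ and pass to the limit under the integral sign. Translate a path of length $N\ge2$ so that $1$ is an interior vertex. Its dipoles then shrink to two different fixed points, and it contributes $O(C^Ne^{-(N-1)\ell})$ to $\log\Psi$. Also $Z\to1$. The edge $[1,A_i]$ has unit charges at $y\to0$ and $A_iy\to\infty$. Thus $\Psi$ tends to a product of $n$ copies of
\[
\Psi_0=\frac{u\,\chi(s,s')}{(u-s)^2(u-s')^2}.
\]
It remains to show that $\int^*\Psi_0=c_0$.

For $u\notin[p,1]$ collapse the lens onto the unit circle. By \eqref{E:phase}, we may then replace $\chi$ by $-\frac12|s-s'|^{4/3}$, which is rotation invariant. The Laurent series of $(u-s)^{-2}(u-s')^{-2}$ has no term of total degree $-2$ in $s,s'$. So the integral over $s,s'$ vanishes.

For $p<u<1$ move $L$ across $u$. By \eqref{E:res}, the integral over $s,s'$ is $4\pi i\,\omega'(u)$, where
\[
\omega(u)=u^{1/3}\int_{L'}s^{-2/3}(s-u)^{-2/3}\,ds.
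\]
Adding the two point terms of \eqref{E:star}, we get
\[
\int^*\Psi_0=4\pi i\Bigl(\omega(1)+\int_Ls^{-2/3}(1-s)^{-2/3}\,ds\Bigr).
\]
The substitution $s\mapsto1/s$ shows that the two summands are equal. Collapsing $L$ onto $[-1,0]$, each is
\[
i\sqrt3\int_0^1r^{-2/3}(1+r)^{-2/3}\,dr=\frac{i\sqrt3}2\,\mathrm B(\tfrac13,\tfrac13).
\]
Thus $\int^*\Psi_0=c_0$.
\end{proof}

\begin{proposition}\label{P:cuts}
For $x$ over the outer boundary, $G(x,y)$ does not depend on the cuts. For complex $x$ the same is true of $|G(x,y)|$.
\end{proposition}

\begin{proof}
The braid group acts transitively on unlabeled systems of cuts up to isotopy, and its standard generators act by slides. By Lemma \ref{L:cauchy} it is therefore enough to treat one slide. Let $\tilde\Psi$ be the integrand formed with the new generators. By Corollary \ref{C:slide}, $c_0^nG$ is the integral of the old integrand $\Psi$ over lenses along the new cuts. Translating each triple $(u_k,s_k,s_k')$ by a suitable element of $\Gamma$ identifies these contours with those prescribed for $\tilde\Psi$.

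Take first $\dd_0=(y)$. Put $s_k,s_k'$ on $I_k$, with $u_k$ just before them. For $\tilde\Psi$ the flux beyond each new lens is $1$. For $\Psi$ this holds for the old lenses, and hence for the new ones by Remark \ref{R:neutral}. By Lemma \ref{L:basic}(iv), the two integrands have the same function $J$.

The increment in Lemma \ref{L:basic}(ii) depends only on $J$ and $\ee$, and does not change when $\ee$ is translated. All the configurations we need arise from the present one by adding divisors of degree zero. So $\|\Psi\|/\|\tilde\Psi\|$ is one and the same constant $\lambda>0$ for all of them, in $G$ as well as in $U_1$. Proposition \ref{P:U}, applied to both systems of cuts, gives $\lambda=1$. For $x$ over the outer boundary, both branches are positive when the variables lie over the boundaries of the holes, so they coincide.
\end{proof}

\section{A uniform upper bound}\label{S:bound}

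\begin{proposition}\label{P:bound}
Let $K\subset\HH$ be a union of $n$ disjoint closed disks, and let $\varepsilon>0$. There is a constant $C=C(K,\varepsilon)$ with the following property. Let $D=H\setminus K$, where $H$ is a simply connected domain with $K\subset H\subset\HH$. Let $y$ lie over the outer boundary, and let $x\in\Omega\setminus\Gamma y$ have $\rho$-distance at least $\varepsilon$ from the boundaries of the holes. Then
\[
|G(x,y)|\le C\max_{A\in\Gamma}\bigl|[x,y]_A\bigr|^{-5/4}.
\]
\end{proposition}

\begin{proof}
The inclusion $D\subset\HH\setminus K$ is a homotopy equivalence. So the Schwarz lemma gives a uniform $\ell_0$, and Dirichlet's principle gives $\mathcal E(p)\gtrsim|p|^2$. If the proposition fails, it fails along a sequence with a fixed ribbon graph whose edge lengths are bounded or tend to infinity. By Proposition \ref{P:cuts} we are free to choose the cuts. We will choose them in the same way for all terms, so that the sequence is regular. By Lemma \ref{L:basic}(iii), the choice of the lift $x$ matters only modulo $2\ZZ^n$. So we may assume that $x$ lies over a fixed vertex of $\mathsf T$.

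\emph{Step 1: Every neck borders the outer boundary.} Otherwise its leaves give essential arcs in $D$ with both ends on $K$. This family has modulus tending to infinity, since the strip is long and of bounded width. But essential arcs with both ends on $K$ have spherical length bounded below, so the modulus is bounded.

\emph{Step 2: Choice of the cuts.} Suppose that the $i$th hole borders necks. Order their leaves by their endpoints along the outer boundary, starting from $b$. Let $\sigma_i^-$ be the leaf half a unit before the first of these necks, and $\sigma_i^+$ the leaf half a unit after the last. They divide $D$ into two parts. Let $Q_i$ be the part which does not border $b$. It contains all necks of the $i$th hole. Fix a point $p_i$ on the boundary of this hole, outside $Q_i$ and at distance at least $1/2$ from $\sigma_i^\pm$. Since leaves do not cross, $Q_k\subset Q_i$ whenever the $k$th hole borders necks and lies in $Q_i$.

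For such holes we take $\sigma_i=\sigma_i^-$. Any other hole lies in a component of the complement of the necks and of the $\sigma_k^\pm$. This component consists of boundedly many strips of bounded size, and by Step 1 it borders an arc of the outer boundary of length $\gtrsim1$. We draw the cut inside it, in a fixed isotopy class. All lenses along these cuts, and along the $\sigma_i^+$, can be taken tame.

\emph{Step 3: The fluxes.} We write fluxes as $-3j/2$ and put
\[
h_j=h(-3j/2)=\frac{j(3j+2)}8.
\]
Then $h_0=0$ and $h_1=5/8$, but $h_{-1}=1/8$. Our aim is to avoid negative $j$.

If a neck has the outer boundary on both sides, take the flux on the side away from $b$. By Remark \ref{R:neutral}, $j=1$ if $x$ projects to that side, and $j=0$ otherwise.

For a leaf in a neck of the $i$th hole, take the flux on the side facing $\sigma_i^-$ within $Q_i$. By \eqref{E:flux} and Remark \ref{R:neutral}, $j$ is an integer. If $u_i$ lies over $p_i$, then $j$ is the same for all these leaves, except that it increases by one on passing $x$. A full turn of $u_i$ changes all these values by $2$. Hence $p_i$ has a lift $u_i^*\in I_i$ such that $j\in\{0,1,2\}$ on all these leaves when $u_i=u_i^*$.

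The point $u_i^*$ divides $I_i$ into two half-lines. As $u_i$ moves out along one of them, $I_i^-$, each passage across a leaf raises $j$ by $2$. Along the other, $I_i^+$, each passage lowers $j$ by $2$.

Now suppose that the lens is moved across $Q_i$ to $\sigma_i^+$. Its charge $-4$ crosses each of these leaves, so the flux on the side facing $\sigma_i^+$ becomes
\[
1-\bigl(-\tfrac32j+4\bigr)=-\tfrac32(2-j).
\]
Thus this move replaces $j$ by $2-j$. It does not affect the other necks.

\emph{Step 4: Splitting the integral.} For each hole which borders necks, split the integral over $u_i$ at $u_i^*$. In the part with $u_i\in I_i^+$, move the lens to $\sigma_i^+$. The move consists of isotopies and of slides over the holes in $Q_i$, and it does not sweep over $p_i$. We treat each hole before the holes in its region $Q_i$. The variables of those holes are then still unrestricted, so Corollary \ref{C:slide} applies.

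We obtain at most $2^n$ integrals over tame lenses. In each of them, every leaf $\lambda$ of a neck has
\[
j=j_0(\lambda)+2k(\lambda),\qquad j_0(\lambda)\in\{0,1,2\}.
\]
Here $j_0$ is constant on each neck, and $k(\lambda)\ge0$ counts the passages of the relevant $u_i$ on its way from $u_i^*$.

\emph{Step 5: The estimate.} We have $h_{j_0+2k}\ge h_{j_0}+k^2$. Let $\ell_1$ be the total length of the necks with $j_0=1$. By \eqref{E:size} and \eqref{E:passes},
\[
(\rho(x)\rho(y))^{-5/8}|G(x,y)|\lesssim\min(1,\dist_\Sigma(x,y))^{-5/4}e^{-5\ell_1/8}.
\]
If $\dist_\Sigma(x,y)\le1$, the proposition follows from \eqref{E:bracket}.

Otherwise, note that all $j$ are even when $x$ is merged with $y$, and that moving $x$ across a leaf changes $j$ by one. So the necks with $j_0=1$ are those which the path in $\mathsf T$ from $y$ to $x$, projected to $\mathsf G$, traverses an odd number of times. Hence some simple path in $\mathsf G$ joins the images of $y$ and $x$ and uses no other necks. Lifting it and using \eqref{E:bracket}, we find $A$ with $\{x,Ay\}\lesssim e^{\ell_1/2}$. This gives the bound along the sequence, a contradiction.
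\end{proof}

\section{The non-intersection probability}\label{S:main}

\begin{theorem}\label{T:main}
Let $D\subset\UU$ be a domain which agrees with $\UU$ near $a$ and $b$ and has $n\ge1$ holes, none of which is a point. Then \eqref{E:main} holds for every $S\subset\{1,\dots,n\}$, with $G$ given by \eqref{E:G} for any system of cuts. In particular,
\[
P_{\UU,a\to b}\{\gamma\subset D\}=\sum_S\left|\frac{(a-b)^2}{\varphi'(x_S)\varphi'(y)}\right|^{5/8}G(x_S,y).
\]
\end{theorem}

\begin{proof}
The measure $|a-b|^{-5/4}P_{\UU,a\to b}$, restricted to $\{\gamma\subset D\}$, is conformally covariant with weight $5/8$ at $a$ and $b$. This is Beffara's observation; see \cite[Lemma 4.1]{Bauer}. It holds by \cite{LSW} on the event that $\gamma$ stays in a given simply connected subdomain of $D$, and countably many such events cover $\{\gamma\subset D\}$. By Koebe's circle domain theorem, we may therefore replace $D$ by $\HH\setminus K$, where $K$ is a union of disjoint closed disks, and let $\gamma$ run from $0$ to $\infty$.

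Let $\tau$ be the hitting time of $K$, and define $M_t$ for $t<\tau$ by \eqref{E:M}, with $x_0=x_S$. We must show that the probability in question is $M_0$. By Proposition \ref{P:PDE} and Corollary \ref{C:mart}, $M$ is a local martingale.

The boundary Poisson kernel of a domain is the sum of those of its universal cover. Hence
\[
\mathsf e_t=\psi_t'(W_t)\psi_t'(\infty)\sum_{A\in\Gamma_t}[x_t,y_t]_A^{-2}
\]
is the probability that a Brownian excursion in $\HH$ from $W_t$ to $\infty$ avoids $g_t(K)$. Proposition \ref{P:bound}, with $H=\HH\setminus\gamma[0,t]$, gives
\[
|M_t|\le C\,\mathsf e_t^{5/8}\le C.
\]
So $M_t$ has a limit as $t\nearrow\tau$, and $M_0$ is the expectation of this limit. We now identify it.

\emph{The case $\tau<\infty$.} We show that $\liminf\mathsf e_t=0$, following the idea of \cite[Lemma 6.3]{LSW}. Let $z_0=\gamma_\tau$, and let $\eta$ be the radius of the disk of $K$ which ends at $z_0$. Continue $\eta$ from the center of the disk to $\infty$ as a simple path in $\HH\setminus\gamma[0,\tau]$. Fix $r_1$ so small that the disk of radius $2r_1$ about $z_0$ misses $\RR$ and this continuation. For small $r$, let $t$ be the first time with $|\gamma_t-z_0|=r$. The segment from $\gamma_t$ to $z_0$, followed by our path, divides $\HH\setminus\gamma[0,t]$ into a left and a right part.

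Let $z\in\eta$ with $2r\le|z-z_0|\le r_1$. Consider a Brownian motion from $z$ in the annulus about $z_0$ with radii $|z-z_0|/2$ and $2|z-z_0|$. With probability bounded below, it leaves $\eta$ on a prescribed side while still inside $K$, and then goes around the annulus to the other side of $\eta$. It must hit $\gamma[0,t]$ on the way, and it does so first from the prescribed side. Hence $\arg(g_t(z)-W_t)\in[\theta,\pi-\theta]$ for an absolute constant $\theta>0$.

Thus $g_t(K)-W_t$ contains an arc in this cone. By Koebe's theorem, the hyperbolic diameter of the arc tends to infinity as $r\to0$. So the arc crosses more and more dyadic annuli about $0$. In each of them the excursion hits it with conditional probability bounded below. Therefore $\mathsf e_t\to0$ along these times, and the limit of $M$ is $0$.

\emph{The case $\tau=\infty$.} Let $S'$ be the set of holes to the left of $\gamma$. For $z$ in one of these holes, $\arg(g_t(z)-W_t)\to\pi$; see \cite{Schramm}. The image under $g_t$ of the union of these holes has bounded hyperbolic diameter in $\HH$, because the union is a compact subset of the left component of $\HH\setminus\gamma$. The same holds on the right, with limit $0$. Hence the two groups of holes in $g_t(K)$ lie in disks $\Delta_\pm$ with real centers $\xi_-<W_t<\xi_+$ and radii
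\[
r_\pm=o(|\xi_\pm-W_t|).
\]
If a group is empty, we omit its disk. We write $k\Delta_\pm$ for the concentric disks with $k$ times the radius. By Proposition \ref{P:cuts} we may draw the cuts inside $\Delta_\pm$.

By reflection, $\varphi_t^{-1}$ has a univalent branch $\psi$ on $O=\hat\CC\setminus(\Delta_-\cup\Delta_+)$ with $\psi(\infty)=y_t$. The vertical ray from $W_t$ has the holes in $S'$ on its left, whereas $x_t$ belongs to a simple curve with the holes in $S$ on its left. So $x_t=B\psi(W_t)$, where $[B]=\pm(1_S-1_{S'})$. Consider
\[
F(z)=\bigl[(B\psi)'(z)\,\psi'(\infty)\bigr]^{5/8}G(B\psi(z),y_t),\qquad F(W_t)=M_t.
\]

By Remark \ref{R:neutral}, a circle about $\Delta_\pm$ has flux zero on the side of the holes. Put the integration variables over the boundaries of the holes. By Lemma \ref{L:basic}(i), the argument of the integrand of $F$ then returns to its value when $z$ goes around the circle. By symmetry it does so already after the upper half of the circle. Thus $F$ is single-valued, and we are on the positive branch on all of $O\cap\RR$. By \eqref{E:fusion} and Proposition \ref{P:U}, $F$ is holomorphic on $O$ with
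\[
F(\infty)=U_B=1\{S=S'\}.
\]

We claim that $F$ is bounded on $\partial(2\Delta_\pm)$, uniformly for large $t$. From the upper halves of these circles, the outer boundary has harmonic measure bounded below. A point at $\rho$-distance $\varepsilon<\pi/2$ from a hole sees that hole with harmonic measure at least $1-\varepsilon/\pi$. So Proposition \ref{P:bound} applies with a fixed $\varepsilon$, and gives
\[
|F(z)|\le C\max_A|\phi_A'(z)|^{5/8},\qquad\phi_A=\frac{\psi'(\infty)}{y_t-A\psi}.
\]
Each $\phi_A$ is holomorphic and univalent on $3\Delta_\pm\setminus\Delta_\pm$. At real points $|\phi_A'|$ is one term of an excursion probability, so it is at most $1$. Koebe's distortion theorem proves the claim.

Cauchy's formula now gives
\[
|F(W_t)-F(\infty)|\lesssim\sum_\pm\frac{r_\pm}{|\xi_\pm-W_t|}\longrightarrow0.
\]
So the limit of $M$ is $1\{\tau=\infty,\ S'=S\}$, and the theorem follows.
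\end{proof}

\begin{remark}
By Proposition \ref{P:PDE}, the partition function of $\SLE_{8/3}$ is real analytic in the endpoints and the moduli of the domain. For $D=\{q<|z|<1\}$, the sum of the two terms in Theorem \ref{T:main} is the solution of the initial/boundary-value problem of \cite{Bauer}.
\end{remark}

\begin{remark}
The theorem records on which side the curve passes each hole. For $n\ge2$ it does not separate the homotopy classes with the same $S$. We also do not treat endpoints on different boundary components. The value $\kappa=8/3$ enters through Corollary \ref{C:mart}, and again through the cube root of unity in Lemma \ref{L:three}, which is the reason that three integrations for each hole suffice.
\end{remark}

\end{document}
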